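\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bB}{\mathbb B}
\newcommand{\bH}{\mathbb H}
\newcommand{\bU}{\mathbb U}
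\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ks}{\kappa_\sigma}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ddiv}{\operatorname{div}}

\title{Abundance and indices for foliations of numerical dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 32J25, 37F75}
\keywords{Foliations, global index, abundance, numerical dimension zero}

\begin{document}

\begin{abstract}
We prove abundance for log canonical foliated triples of numerical dimension zero, in every dimension and rank. The first non-vanishing plurigenus occurs in bounded degree, provided that the classical index conjecture holds up to the dimension of the algebraic part. For purely transcendental foliations we determine, unconditionally, the exact set of indices in each dimension.
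\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\C$.

Liu and Qin \cite{LQ26} proved that if $(X,\cF,B)$ is a projective lc foliated triple of dimension at most three, with $K_\cF+B\equiv0$ and with coefficients in a fixed rational DCC set, then a bounded multiple of $K_\cF+B$ is linearly trivial. We remove the restriction on the dimension and replace numerical triviality by the birational condition $\ks(K_\cF+B)=0$. We also compute exactly the indices of the transcendental part of $\cF$.

For a positive integer $m$, let $\lambda(m):=\frac12\sum\varphi(q)$, where $\varphi$ is Euler's function and $q$ runs over the prime powers $q>2$ that exactly divide $m$. Put $w(m):=\lambda(m)+1$ if exactly one of $3$ and $4$ is among these $q$, and $w(m):=\lambda(m)$ otherwise. For $d\ge2$ set
\[
\mathsf S_d:=\{m\mid w(m)\le d\},\qquad L(d):=\lcm\mathsf S_d=\lcm\{q\mid\varphi(q)\le2d\},
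\]
and set $L(0)=L(1)=1$. We write $(\mathrm{Ind}_a)$ for the classical index conjecture in dimension at most $a$. It says that for each DCC set $\cI\subset[0,1]\cap\Q$ there is an integer $I>0$ such that $I(K_F+B_F)\sim0$ for all projective lc pairs $(F,B_F)$ with $\dim F\le a$, $B_F\in\cI$ and $K_F+B_F\equiv0$.

\begin{thm}[Index theorem in numerical dimension zero]\label{thm:main}
Let $a\ge0$ be an integer for which $(\mathrm{Ind}_a)$ holds, and let $\cI\subset[0,1]\cap\Q$ be a DCC set. There is a positive integer $I_0=I_0(a,\cI)$, equal to $1$ if $a=0$, with the following property. If $(X,\cF,B)$ is a projective lc foliated triple of dimension $n$ and algebraic rank $a$ with
\[
\ks(K_\cF+B)=0\quad\text{and}\quad B\in\cI,
\]
then $H^0(X,\lfloor I(K_\cF+B)\rfloor)\ne0$ for $I=\lcm(I_0,L(n-a))$. In particular, $I(K_\cF+B)\sim0$ if $K_\cF+B\equiv0$.
\end{thm}

The hypothesis $(\mathrm{Ind}_a)$ is necessary, as the case $\cF=TX$ shows. It is a theorem for $a\le3$ \cite{Xu20,Jia21}, so it holds for every foliation $\cF\ne TX$ on a fourfold. The recent preprint \cite{OAI26} gives a proof for all $a$ and finite $\cI$, which suffices by \cite{HMX14}. With that result, Theorem \ref{thm:main} applies to all foliations, and its last sentence is \cite[Conjecture 5.3]{LMX24}. None of our other main results uses $(\mathrm{Ind}_a)$.

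\begin{thm}[Indices of purely transcendental foliations]\label{thm:exact}
Let $\cF$ be a purely transcendental foliation on a normal projective variety $X$ of dimension $d\ge2$, with $K_\cF$ $\Q$-Cartier and $\ks(K_\cF)=0$. Then there is $m\in\mathsf S_d$ such that, for $k\geq1$, $H^0(X,kK_\cF)\ne0$ if and only if $m\mid k$.

Conversely, every $m\in\mathsf S_d$ occurs for a canonical purely transcendental foliation with $K_\cF\equiv0$ on a $d$-fold with quotient singularities.
\end{thm}

Thus the constant $L(n)$ in the case $a=0$ of Theorem \ref{thm:main} is the least possible. The first sets are
\begin{gather*}
\mathsf S_2=\{1,2,3,4,5,6,8,10,12\},\qquad \mathsf S_3=\mathsf S_2\cup\{7,9,14,18\},\\
\mathsf S_4=\mathsf S_3\cup\{15,16,20,24,30,40,60\}.
\end{gather*}

\begin{thm}[Abundance in numerical dimension zero]\label{thm:abundance}
Let $(X,\cF,B)$ be a projective lc foliated triple, with real coefficients, such that $\ks(K_\cF+B)=0$. Then $K_\cF+B$ is $\R$-linearly equivalent to an effective divisor.
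\end{thm}

The closest earlier results are the following.
\begin{enumerate}
\item For canonical foliations on surfaces, abundance in numerical dimension zero is due to McQuillan \cite{McQ08}, and the list $\mathsf S_2$ to Pereira \cite{Per05}.
\item For threefolds with $K_\cF+B\equiv0$, abundance is proved in \cite{CS21,CS26,LLM23} and the index is bounded in \cite{LLM23,LQ26}. Rank two canonical foliations of numerical dimension zero on threefolds are described in \cite{DO22}.
\item In any dimension, abundance in numerical dimension zero is known for algebraically integrable foliations \cite{DLM23,CHLX23}. In the numerically trivial case it is also known, on mildly singular varieties, for canonical foliations of corank one \cite{LPT18,Dru21,DO22}, in rank one \cite{CS26}, and for regular numerically flat foliations \cite{DPPT24}.
\end{enumerate}

Liu and Qin bound the index of a canonical, non-algebraically integrable Calabi--Yau foliation on a threefold by $30$, and ask for a classification by index. We find the indices that occur.

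\begin{cor}\label{cor:three}
The indices of canonical, non-algebraically integrable foliations with $K_\cF\equiv0$ on normal projective threefolds are exactly $1,2,\dots,10,12,14,18$.
\end{cor}

\begin{rem}
We neither use nor construct minimal models of non-algebraically integrable foliations. The constant $I_0$ is not made explicit for $a>0$, and we prove nothing about foliations with $\kappa=0<\ks$.
\end{rem}

\subsection*{Some ideas of the proof}
Section \ref{sec:reduction} separates the algebraic part, which leaves a purely transcendental foliation $\cG$. Sections of an ample bundle separate jets of superlinear order along its leaves. From this we obtain a unitary flat subbundle of $\cG$ away from $N_\sigma(K_\cG)$. This step is in the spirit of the algebraicity criteria of \cite{Bos01,BM16,Dru18} and the flatness criteria of \cite{HP19,CCM21}, and it uses a variant of the orthogonality estimate of \cite{BDPP13}.

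The flat sections are multivalued vector fields with poles. We show that their flows nevertheless exist meromorphically for all times, and that they generate commutative algebraic groups on leaf closures. Here Shafarevich maps are used as in Pereira--Touzet \cite{PT13}. Iterating, we filter $\cG$ by pieces of a rational local system of rank at most $2d$. This local system plays the role of the period lattice in \cite{LQ26}. As in \cite{CS26}, finiteness of determinants comes from a theorem of Deligne.

\section{Preliminaries}\label{sec:prelim}

Our conventions for pairs are those of \cite{KM98}, and for foliated triples those of \cite{DLM23}. Thus $(X,\cF,B)$ is lc if $B\ge0$ and all discrepancies are at least $0$ for invariant divisors and at least $-1$ for the others.

A foliation is \emph{purely transcendental} if no positive-dimensional subvariety through a very general point is tangent to it. Every foliation $\cF$ can be written as $f^{-1}\cG$, where $f\colon X\dashrightarrow Z$ has connected general fibers and $\cG$ is purely transcendental \cite[\S2.3]{LPT18}. We call $\cG$ the \emph{transcendental part} of $\cF$. The foliation induced by $f$ is the \emph{algebraic part}, and its rank is the \emph{algebraic rank}.

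The rational first integrals of a foliation $\cG$ define a rational map with connected general fibers. A very general leaf is Zariski dense in its fiber \cite{Bon06}. We call these fibers the \emph{leaf closures} and denote their dimension by $\delta(\cG)$.

\begin{thm}\label{thm:CP}
\begin{enumerate}
\item \cite[Theorem 1.1]{CP19}, \cite{BDPP13}. If $\cG$ is purely transcendental on a projective manifold, then $-c_1(\cS)$ is pseudo-effective for every subsheaf $\cS\subset\cG$.
\item \cite[Theorem 3.4]{CP19}, \cite[Proposition 4.1]{Dru17}. Let $(Y,\Delta)$ be a projective $\Q$-factorial lc pair, let $\cH$ be induced by an equidimensional contraction of $Y$, and let $\Delta^h$ be the horizontal part of $\Delta$. If $K_Y+\Delta$ is pseudo-effective on a very general fiber, then $K_\cH+\Delta^h$ is pseudo-effective.
\end{enumerate}
\end{thm}

The following properties of the divisorial Zariski decomposition will be used constantly.

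\begin{lem}[{\cite[III.1, V.1, V.2]{Nak04}, \cite[\S3]{Bou04}}]\label{lem:nu}
Let $D,D'$ be pseudo-effective $\R$-Cartier divisors, on a smooth variety whenever $N_\sigma$ appears.
\begin{enumerate}
\item $\ks(D)=0$ if and only if $D\equiv N_\sigma(D)$. The condition $\ks=0$ is unaffected by pulling back along a surjective morphism, and by adding an effective exceptional divisor to a birational pullback.
\item If $\ks(D+D')=0$, then $\ks(D)=\ks(D')=0$ and $N_\sigma(D+D')=N_\sigma(D)+N_\sigma(D')$.
\item If $D\ge0$ and $\ks(D)=0$, then $D=N_\sigma(D)$ and $[D]$ is the only closed positive current in its class. Every pseudo-effective divisor supported on $\Supp D$ is effective.
\end{enumerate}
\end{lem}

\begin{thm}\label{thm:ai}
Let $(Y,\cH,B)$ be a projective lc foliated triple with $\cH$ algebraically integrable.
\begin{enumerate}
\item \cite{CHLX23}. If the triple is foliated log smooth and $\ks(K_\cH+B)=0$, then a $(K_\cH+B)$-MMP with scaling ends with an lc triple whose adjoint divisor is numerically trivial.
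\item \cite[Theorem 1.4]{DLM23}. If $K_\cH+B\equiv0$, then $K_\cH+B\sim_\R0$.
\item \cite[Proposition 3.6, Theorem 3.10]{ACSS21}. After a crepant modification, whose new boundary components have coefficient one, the following hold. The variety $Y$ is $\Q$-factorial klt, $(Y,B)$ is lc, $\cH$ is induced by an equidimensional contraction $Y\to Z$ with $Z$ smooth, and $K_\cH+B$ is the moduli part over $Z$ of an lc pair $(Y,B+G)$ with $G$ vertical.
\item \cite[Proposition 3.2]{ACSS21}. Suppose that $Y$ is $\Q$-factorial and $\cH$ is induced by a contraction. On the normalization $S$ of a horizontal component of $\lfloor B\rfloor$, the Poincar\'e residue defines an lc triple $(S,\cH_S,B_S)$ with $K_{\cH_S}+B_S=(K_\cH+B)|_S$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:fibrations}
Let $(Y,B)$ be a projective lc $\Q$-pair and $Y\to Z$ a contraction with $K_Y+B\sim_{\Q,Z}0$.
\begin{enumerate}
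\item \cite[Theorem 3.3]{Amb05}. If the generic fiber is klt and the moduli part is numerically trivial, then the generic fiber, with its boundary, becomes a constant pair over a finite extension of $\C(Z)$.
\item \cite[Theorem 1.15]{Bir22}. If $S$ is a horizontal lc place, then the algebraic closure of $\C(Z)$ in $\C(S)$ has degree over $\C(Z)$ bounded in terms of $\dim Y-\dim Z$.
\end{enumerate}
\end{thm}

Birkar bounds the Stein degree of lc centers in terms of $\dim Y$. To get (2), pass to a dlt model containing $S$ and restrict over a general complete intersection curve of $Z$.

\begin{thm}[{\cite[Corollary B]{CDY22}}]\label{thm:CDY}
Let $W$ be a quasi-projective manifold and $\rho$ a Zariski dense representation of $\pi_1(W)$ in a complex semisimple group. After a finite \'etale cover and a proper birational modification of $W$, there is a dominant morphism $W\to Y$ such that $\rho$ factors through $\pi_1(Y)$ and all non-constant entire curves of $Y$ lie in one proper Zariski closed subset.
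\end{thm}

\section{Reduction}\label{sec:reduction}

In this section we reduce Theorems \ref{thm:main} and \ref{thm:abundance} to Theorem \ref{thm:exact}.

\begin{prop}\label{prop:ai}
Assume $(\mathrm{Ind}_a)$ and let $\cI\subset[0,1]\cap\Q$ be a DCC set. There is $I_0=I_0(a,\cI)$ such that $I_0(K_\cH+B)\sim0$ for every projective lc triple $(Y,\cH,B)$ with $\cH$ algebraically integrable of rank $a$, $B\in\cI$ and $K_\cH+B\equiv0$.
\end{prop}
\begin{proof}
We use induction on $a$, and ``bounded'' means bounded in terms of $a$ and $\cI$. For $a=0$ we have $B=0$ and $I_0=1$.

\medskip\noindent\textbf{Step 1.} We restate the problem. We may assume that $0,1\in\cI$ and that $Y\to Z$ is as in Theorem \ref{thm:ai}(3). The boundary $B$ is horizontal, and the generic fiber $(F,B_F)$ is an lc Calabi--Yau pair over $k:=\C(Z)$. By $(\mathrm{Ind}_a)$ there are a bounded even integer $m$ and a rational $m$-canonical form $\tau$ on $F$ with divisor $-mB_F$. By Theorem \ref{thm:ai}(2), for some $\ell$ there is a rational section $\sigma$ of $\ell mK_\cH$ with divisor $-\ell mB$. Write
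\[
\sigma=c\,\tau^\ell,\qquad c\in k^*.
\]
A trivialization of $em(K_\cH+B)$ has the form $u\tau^e$ with $u\in k^*$, and is characterized by $(u\tau^e)^\ell\in\C^*\sigma^e$. Hence
\begin{equation}\label{eq:kummer}
em(K_\cH+B)\sim0\iff c^e\in(k^*)^\ell .
\end{equation}

\medskip\noindent\textbf{Step 2.} Suppose that $(F,B_F)$ is klt. By Theorem \ref{thm:fibrations}(1) there is a finite Galois extension $k'/k$ over which $(F,B_F)$ is a constant pair $(F_0,B_0)$. Write $\tau=b\tau_0$, with $\tau_0$ defined on $F_0$ and $b\in k'^*$. Let $Z'$ be the normalization of $Z$ in $k'$. Since the triple is lc, $\sigma$ has no pole along any vertical divisor over $Y$. So its pullback $cb^\ell\tau_0^\ell$ has no vertical pole on $F_0\times Z'$, and $cb^\ell$ is constant.

The group scheme $\Aut(F_0,B_0)$ acts on $\C\tau_0$ by a character $\chi$. As $\int_{F_0}|\tau_0|^{2/m}<\infty$, we have $|\chi|=1$, so $\chi$ factors through the group of components $\pi_0$. The descent datum gives a homomorphism $\operatorname{Gal}(k'/k)\to\pi_0$, and the Galois group acts on $b$ through $\chi^{\pm1}$. A component of finite order contains an automorphism $\alpha$ of finite order. The crepant quotient of $(F_0,B_0)$ by $\alpha$ is a klt Calabi--Yau pair with coefficients in the DCC set $\{1-(1-x)/j\mid x\in\cI,\ j\ge1\}$. By $(\mathrm{Ind}_a)$, $\tau_0^e$ is $\alpha$-invariant for some $e$ depending only on $a$ and $\cI$. Thus $b^e\in k$ and $c^e\in(k^*)^\ell$.

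\medskip\noindent\textbf{Step 3.} Suppose that $(F,B_F)$ is not klt. After extracting a horizontal lc place \cite[Corollary 1.4.3]{BCHM10}, we get a triple $(S,\cH_S,B_S)$ of rank $a-1$ as in Theorem \ref{thm:ai}(4). Its boundary is horizontal and is the usual different on the generic fiber, so its coefficients lie in a fixed rational DCC set. Let $k_S$ be the algebraic closure of $k$ in $\C(S)$. We have $\operatorname{Res}\sigma=c(\operatorname{Res}\tau)^\ell$. By induction and \eqref{eq:kummer} on $S$, $c^e\in(k_S^*)^\ell$ for a bounded $e$. Taking norms gives $c^{e[k_S:k]}\in(k^*)^\ell$, and $[k_S:k]$ is bounded by Theorem \ref{thm:fibrations}(2).
\end{proof}

\begin{prop}\label{prop:reduction}
The first assertion of Theorem \ref{thm:exact} implies Theorems \ref{thm:main} and \ref{thm:abundance}.
\end{prop}
\begin{proof}
Take a foliated log resolution $\pi\colon Y\to X$ of $B$ and the algebraic part of $\cF$ \cite[Theorem 2.2]{ACSS21}. The algebraic part $\cH$ of $\cF_Y:=\pi^{-1}\cF$ is then induced by an equidimensional toroidal contraction $f\colon Y\to Z$ with $Z$ smooth of dimension $n-a$, and $\cF_Y=f^{-1}\cG$ with $\cG$ purely transcendental. Let $\Delta$ be the sum of $\pi_*^{-1}B$ and the reduced exceptional divisor. Then $\ks(K_{\cF_Y}+\Delta)=0$. The injection $\cF_Y/\cH\to f^*\cG$, defined in codimension one, gives
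\[
K_{\cF_Y}\sim K_\cH+f^*K_\cG+R,\qquad R\ge0.
\]
On a very general fiber $K_{\cF_Y}+\Delta$ agrees with $K_Y+\Delta$. By Theorem \ref{thm:CP}, both $K_\cH+\Delta^h$ and $K_\cG$ are therefore pseudo-effective. By Lemma \ref{lem:nu}, both have $\ks=0$.

Theorem \ref{thm:exact} gives a non-zero section of $L(n-a)K_\cG$; note that $\cG=0$ if $n-a\le1$. By Theorem \ref{thm:ai}(1) and (2), $K_\cH+\Delta^h$ is $\R$-linearly effective. Pushing forward to $X$ proves Theorem \ref{thm:abundance}.

Under the hypotheses of Theorem \ref{thm:main}, apply Proposition \ref{prop:ai}, with $\cI\cup\{1\}$, to the model given by Theorem \ref{thm:ai}(1). We obtain a non-zero section of $\lfloor I_0(K_\cH+\Delta^h)\rfloor$. Multiplying powers of the two sections and pushing forward shows that $I(K_\cF+B)\sim D$ for some $D\ge0$. If $K_\cF+B\equiv0$, then $D=0$.
\end{proof}

\section{Preliminaries on flat bundles and Hodge theory}\label{sec:flat}

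In Sections \ref{sec:flat}--\ref{sec:trans}, $Z$ is a projective manifold of dimension $d$, $A$ is a sufficiently ample divisor, and $\omega\in c_1(A)$ is a K\"ahler form.

\begin{defn}
A dense Zariski open set $W\subset Z$ is \emph{large} if the reduced divisorial part $N=\sum N_i$ of $Z\setminus W$ satisfies $\ks(N)=0$. We fix such a $W$ and freely remove closed subsets of codimension at least two from it. A torsion-free sheaf on $Z$ is \emph{null} if its first Chern class is a real combination of the $N_i$. A \emph{null foliation} is a purely transcendental foliation that is null as a sheaf.

A \emph{cover} is a connected finite \'etale Galois cover $\hat W\to W$, with a smooth projective equivariant compactification $\hat Z\to Z$, which we blow up as needed. Hats denote pullbacks.
\end{defn}

By Lemma \ref{lem:nu}, $\hat W$ is large. Null foliations pull back to null foliations.

A function $u$ on $W$ has \emph{logarithmic growth} if $u\le c-c\log\operatorname{dist}(\cdot,Z\setminus W)$ for some $c>0$. For an $\omega$-psh function it suffices to check this near general points of $N$, because psh functions extend across codimension two. Let $s_N$ be the canonical section of $\cO_Z(N)$, measured in a smooth metric with curvature $\vartheta$.

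\begin{lem}\label{lem:concave}
Fix a closed ball $K\subset W$. There are positive integers $t_0$ and $C$ such that:
\begin{enumerate}
\item $\vol(A+tN)$ is constant for $t\ge t_0$;
\item every $\omega$-psh function $u$ on $W$ of logarithmic growth satisfies $u+t_0\log|s_N|\le C+\sup_Ku$, and $\omega+dd^cu$ has finite mass on $W$;
\item every psh function on $W$ of logarithmic growth is constant.
\end{enumerate}
\end{lem}
\begin{proof}
Put $a_i(t):=t-\sigma_{N_i}(A+tN)\ge0$. Every $\sigma_{N_i}$ vanishes on $A+\sum a_i(t)N_i$. Suppose that the $a_i(t)$ are unbounded. Rescaling and using lower semicontinuity, we get a non-zero effective divisor supported on $N$ on which every $\sigma_{N_i}$ vanishes. This contradicts Lemma \ref{lem:nu}(3). So $a_i(t)\le t_0$ for some $t_0$, which gives (1).

In (2), $u+t\log|s_N|$ extends to an $(\omega+t\vartheta)$-psh function for $t\gg0$. Its Lelong number along $N_i$ is at least $\sigma_{N_i}(A+tN)\ge t-t_0$. Hence $u+t_0\log|s_N|$ is $(\omega+t_0\vartheta)$-psh on $Z$. This bounds the mass, and the inequality follows from compactness of normalized quasi-psh functions. In (3), the same extension gives a closed positive current in the class of $tN$. It equals $t[N]$, so $u$ is pluriharmonic on $Z$.
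\end{proof}

A \emph{seminegative seminorm} on a vector bundle is a family of Hermitian seminorms such that $\log|v|$ is psh on the total space. It is a \emph{seminegative metric} if it is positive definite almost everywhere. For a torsion-free sheaf on $Z$, a seminorm over $W$ has \emph{moderate growth} if $\log|v|$ locally has logarithmic growth for every local section $v$ on $Z$. The sheaf is \emph{tempered flat} if it carries a smooth flat Hermitian metric over $W$ such that both the metric and its dual have moderate growth. This property is preserved by tensor operations, flat direct summands and covers.

\begin{lem}\label{lem:flat}
Let $\cV$ be a torsion-free sheaf on $Z$.
\begin{enumerate}
\item Suppose that $c_1(\cV)+tN$ is pseudo-effective for some $t$, and that $h$ is a seminegative metric of moderate growth on $\cV|_W$. Then $\cV$ is null and $(\cV,h)$ is tempered flat.
\item If $\cV$ is tempered flat, its algebraic sections over $W$ are exactly its flat sections.
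\end{enumerate}
\end{lem}
\begin{proof}
(1) The metric $\det h$ is seminegative \cite[\S25]{HPS18}. It defines a closed positive current in $-c_1(\cV)+t'N$ for $t'\gg0$. By Lemma \ref{lem:nu}(2) and (3), this current is a divisor supported on $N$. So $\cV$ is null, and $\det h$ is flat on $W$ and comparable to a product of real powers of the $|s_{N_i}|$. A seminegative metric with flat determinant is smooth and flat \cite[Theorem 5.2]{CaP17}. The dual metric has moderate growth by Cramer's rule.

(2) An algebraic section has constant norm by Lemma \ref{lem:concave}(3), so it is flat. A flat section has bounded norm, so it is meromorphic on $Z$.
\end{proof}

By Theorem \ref{thm:CP}(1), the condition on $c_1$ in (1) holds for every torsion-free quotient of a null subsheaf of a null foliation.

\begin{lem}\label{lem:period}
Let $p$ be a morphism from $W$ to a fine moduli space of polarized abelian varieties with level structure. Then $dp$ vanishes on every null foliation $\cG$.
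\end{lem}
\begin{proof}
The Siegel metric has non-positive bisectional curvature, and its holomorphic sectional curvature is bounded above by a negative constant. It induces a seminegative metric on $\cG/(\cG\cap\ker dp)$, of moderate growth by the Schwarz lemma. This metric is flat by Lemma \ref{lem:flat}. But curvature decreases in subbundles, so at a general point $\langle\Theta_{v\bar v}v,v\rangle<0$ whenever $dp(v)\ne0$.
\end{proof}

\begin{defn}
Let $\cE$ be a null foliation and $\hat Z$ a cover, and let $F\subset\hat Z$ be a very general leaf closure of $\hat\cE$, which we may assume smooth. The cover is of \emph{abelian type} for $\cE$ if $H^1(F,\C)\ne0$. It is of \emph{toric type} if $F$ has a non-constant rational function whose divisor on $F\cap\hat W$ is $\hat\cE$-invariant.
\end{defn}

\begin{lem}[Albanese quotients]\label{lem:alb}
Let $\cE$ be a null foliation with a cover of abelian or toric type, and let $g\colon\hat Z\to S$ be the fibration by leaf closures. There is a null foliation $\cK\subsetneq\cE$ such that $\cE/\cK$ is tempered flat, with local system $\bW$, and the following hold.
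\begin{enumerate}
\item Every irreducible summand of $\bW$ has determinant of finite order. In the toric case $\bW$ has finite monodromy.
\item $\bW\subset\bB_\C$ for a semisimple $\Q$-local system $\bB$ on $W$. Its rank is at most $2(\delta(\cE)-\delta(\cK))$ in the abelian case, and at most $\delta(\cE)-\delta(\cK)$ in the toric case.
\item In the abelian case there are an abelian scheme $\cA'$ over an open subset of $S$ and an $S$-map $\alpha'\colon\hat Z\dashrightarrow\cA'$ with $\hat\cE\cap\ker d\alpha'=\hat\cK$. The local system $g^*H_1(\cA',\C)$ is a direct sum of $\Aut(\C)$-conjugates of summands of $\hat\bW$; in particular it extends to $\hat W$.
\end{enumerate}
\end{lem}
\begin{proof}
\noindent\textbf{Step 1.} We construct a seminegative seminorm of moderate growth on $\cE$.

In the abelian case, let $\cA$ be the relative Albanese scheme of $g$ over an open subset of $S$. Let $\bH:=g^*H_1(\cA,\Q)$, polarized by a Galois invariant integral K\"ahler form. A multisection gives a map $\alpha\colon\hat Z\dashrightarrow\cA$ which is fiberwise a fixed multiple of an Albanese map. Consider the Hodge norm $\|d\alpha(v)\|$ on $\hat\cE$, which is seminegative on a dense open set. Up to a constant it equals $\sup|\eta(v)|$, taken over the holomorphic $1$-forms $\eta$ of $L^2$-norm one on the fiber. By the mean value inequality on plaques, it is locally bounded wherever the foliation induced by $g$ is regular, hence outside codimension two. So it extends to a seminegative seminorm of moderate growth. By equivariance this seminorm descends to $W$, and $\bH$ and $d\alpha|_{\hat\cE}$ descend to a dense open subset of $W$.

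In the toric case, the given function spreads out over a finite cover of $S$. Let $\psi_1,\dots,\psi_k$ be its conjugates over $\C(Z)$, defined on a finite Galois cover $Z'\to Z$. Put $\alpha:=(\psi_i)\colon Z'\dashrightarrow\mathbb G_m^k$, and let $\bH$ be the permutation local system $\Q^k$. A divisor along which some first integral has non-zero order is invariant. Therefore, over $W$, the branch divisor of $Z'$ and the divisors $\ddiv\psi_i$ are invariant. It follows that $\|d\alpha(v)\|^2:=\sum|v(\psi_i)/\psi_i|^2$ is locally bounded in codimension one on $W$. It has moderate growth, being algebraic.

\medskip\noindent\textbf{Step 2.} Let $\cK:=\cE\cap\ker d\alpha$. It is a foliation, and $\cK\ne\cE$ because very general leaves are dense in the fibers of $g$. By Lemma \ref{lem:flat}, $\cE/\cK$ is null and tempered flat, so $\cK$ is null.

On a dense open set, $\cE/\cK$ is a holomorphic subbundle of the last Hodge quotient of $\bH\otimes\cO$. By Griffiths' formula, its curvature is minus the sum of the squared norms of the second fundamental form and of the adjoint Higgs field. Both therefore vanish, so $\bW$ is a local subsystem of $\bH_\C$. This proves (1): in the abelian case we use Deligne's theorem that local subsystems of $\bH_\C$ have determinants of finite order \cite[4.2.8]{Del71}.

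Let $\bB\subset\bH$ be the smallest $\Q$-subsystem with $\bW\subset\bB_\C$. Then $\bB_\C$ is the sum of the conjugates of $\bW$, so it is semisimple and extends to $W$. Along a general leaf closure $F$ in $\hat Z$, respectively $Z'$, the subspace $d\alpha(\cE)$ of the Lie algebra is constant. So the closure of $\alpha(F)$ is invariant under the connected algebraic subgroup $P$ which this subspace generates. The fiber of $\bB$ lies in $H_1(P,\Q)$, and
\begin{equation}\label{eq:P}
\dim P\le\dim\alpha(F)\le\delta(\cE)-\delta(\cK),
\end{equation}
because $\cK$ is tangent to the fibers of $\alpha|_F$. This proves (2).

Finally, the sum of the isotypic components of $H_1(\cA,\Q)$ that meet $\bB$ is a sub-variation of Hodge structure and a direct summand \cite[4.2.6, 4.2.8]{Del71}. The corresponding quotient $\cA'$ of $\cA$ satisfies (3).
\end{proof}

\section{Construction of flat vector fields}\label{sec:jets}

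Throughout this section $\cG$ is a null foliation of rank $r\ge1$, so that $d\ge2$.

\begin{prop}\label{prop:lie}
There is an irreducible tempered flat subbundle $\bU\otimes\cO_W\subset\cG|_W$. The Lie algebra generated by $\bU$ is a unitary local system $\fg$ with the same monodromy group as $\bU$. Moreover, $\fg\otimes\cO_W=\cE|_W$ for a tempered flat null foliation $\cE\subset\cG$.
\end{prop}

\begin{lem}[Jets along transcendental leaves]\label{lem:jets}
There are integers $m_k=o(k)$ such that $H^0(Z,m_kA)$ generates $k$-jets along the leaf of $\cG$ at a very general point $z$.
\end{lem}
\begin{proof}
Let $P$ be the coordinate ring of the complement of a general member of $|A|$, filtered by the spaces $P_m\cong H^0(Z,mA)$. Let $(R,\fm)$ be any quotient of the completed local ring of the leaf at $z$, and fix an integer $t\ge1$. It suffices to find $c$ such that
\begin{equation}\label{eq:jets}
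P_m\to R/\fm^k\quad\text{is surjective whenever}\quad m\ge k/t+c.
\end{equation}
We use induction on $e=\dim R$. The case $e=0$ is clear.

Let $e\ge1$ and let $\mathfrak p_i$ be the primes with $\dim R/\mathfrak p_i=e$. The kernel of $P\to R/\mathfrak p_i$ defines a variety of dimension at least $e$. If equality held, this variety would have a formal branch inside the leaf, so it would be tangent to $\cG$. Hence its dimension is at least $e+1$. Thus, for $b\gg0$, the preimage of $\mathfrak p_i$ in $P_b$ has codimension at least a constant times $b^{e+1}$. The preimage of $\fm^{tb}$ has codimension $O(b^e)$. So some $s\in P_b$ lies in $\fm^{tb}$ and in no $\mathfrak p_i$.

Since $\dim R/sR<e$, there is a constant $c$ that works for $R/sR$. We show by induction on $k$ that it works for $R$. Any element of $R$ is congruent modulo $\fm^k$ to $p+sy$, with $p\in P_m$ and $y\in R$. If $k\le tb$ we are done. Otherwise $m-b\ge(k-tb)/t+c$, so $y$ is congruent modulo $\fm^{k-tb}$ to an element of $P_{m-b}$. This proves \eqref{eq:jets}.
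\end{proof}

Put $D_0:=A+t_0N$ and $v_0:=\vol(D_0)$. We may assume that $\cG\otimes A$ is globally generated.

\begin{lem}\label{lem:polarization}
For each $\epsilon>0$ there are a smooth projective modification $\pi\colon Z'\to Z$ and an ample $\Q$-divisor $M$ on $Z'$ with the following properties: $\pi^*D_0-M$ is effective, $M^d\ge v_0/2$, the sheaf $\pi^*\cG/\mathrm{torsion}$ is locally free, and its dual $\cV$ has maximal $M$-slope at most $\epsilon$.
\end{lem}
\begin{proof}
Take a Fujita approximation $M$ of $D_0$ on a sufficiently high model, with $M^d\ge v_0-s^2$, where $0<s\ll1$. The constants $C_i$ below are independent of all choices.

Let $\cS\subset\cV$ be a saturated subsheaf of rank $q$ and positive degree. The bundle $\cV$ is a subbundle of a sum of copies of $\pi^*A$. Blow up further, pulling back $M$, so that $\cS$ becomes a subbundle. Then $D:=c_1(\cS)=q\pi^*A-Q$ with $Q$ nef, and $Q\cdot M^{d-1}\le r\pi^*A\cdot M^{d-1}\le C_1$. Recall Siu's inequality $\vol(Q_1-Q_2)\ge Q_1^d-dQ_1^{d-1}\cdot Q_2$ for nef $Q_1,Q_2$. It shows that $C_2M-Q$ is big. Hence all intersection numbers of the nef classes $M$, $Q$ and $\pi^*A$ are bounded. Applying it to $M+sq\pi^*A$ and $sQ$ gives
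\[
\vol(M+sD)\ge M^d+ds\,D\cdot M^{d-1}-C_3s^2 .
\]
On the other hand, $\pi_*D=K_\cG+c_1(\cS^\perp)$, where $\cS^\perp\subset\cG$ is the annihilator. By Theorem \ref{thm:CP}(1), $\pi^*K_\cG+E-D$ is pseudo-effective for some exceptional $E\ge0$. So $\vol(M+sD)\le\vol(D_0+sK_\cG)=v_0$ by Lemma \ref{lem:concave}(1). Therefore $D\cdot M^{d-1}\le(1+C_3)s$.
\end{proof}

\begin{lem}\label{lem:sections}
For each $\eta>0$ there are arbitrarily large $j$, and $p\le\eta j$, such that the global sections of $(S^j\cG)^\vee\otimes A^p$ generate a subsheaf of rank at least $(1-\eta)\rk S^j\cG$.
\end{lem}
\begin{proof}
Choose an integer $t\gg1/\eta$, then $\epsilon\ll\eta/t$, and take $M$ and $\cV$ from Lemma \ref{lem:polarization}. Let $H=bM$, with $b$ large and divisible. By the Mehta--Ramanathan theorem, the Harder--Narasimhan filtration of $\cV$ restricts to that of $\cV|_C$ for a general complete intersection curve $C$ of $|H|$. Let $l\to\infty$, $k:=tbl$ and $m:=m_k=o(l)$. For $0\le j\le k$ set
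\[
\cV_j:=S^j\cV\otimes\pi^*A^m\otimes H^l .
\]
Let $\rho_j$ be the rank of the subsheaf of $\cV_j$ generated by global sections, and let $\mathcal M_j$ be the saturation of that subsheaf.

By Lemma \ref{lem:jets}, some subspace $V\subset H^0(Z,mA)$ maps isomorphically onto the leafwise $k$-jets at a general point. Filter $V\otimes\cO_{Z'}$ by the order of vanishing along the leaves. Differentiating $j$ times along local sections of $\cG$ embeds the $j$-th graded piece in $S^j\cV\otimes\pi^*A^m$. Hence
\begin{equation}\label{eq:lower}
\sum_{j\le k}h^0(\cV_j)\ge h^0(H^l)\sum_{j\le k}\rk\cV_j .
\end{equation}
The maximal slope of $\cV_j|_C$ is at most $xH^d$, where $x=l(1+2\epsilon t/v_0+o(1))$. Expanding sections along a general $C$, whose conormal bundle is $(H^{-1})^{\oplus(d-1)}$, we get
\[
h^0(\cV_j)=h^0(\mathcal M_j)\le\rho_j\sum_{0\le i\le x}\binom{i+d-2}{d-2}\bigl((x-i)H^d+1\bigr)=\rho_j\,(1+o(1))\frac{H^dx^d}{d!}.
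\]
Comparison with \eqref{eq:lower} gives $\sum\rho_j\ge(1-\eta/2)\sum\rk\cV_j$ for $l\gg0$. The indices $j\ge k/2$ account for at least half of $\sum\rk\cV_j$, so $\rho_j\ge(1-\eta)\rk\cV_j$ for one of them. Finally, $lH\le(k/t)\pi^*D_0$, and $cA-D_0$ is linearly effective for a fixed $c$. Pushing forward to $Z$ proves the lemma with $p=m+ck/t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lie}]
Let $\cU\subset\cG$ be a non-zero saturated null subsheaf of minimal rank, and put $\cL:=\cU\otimes\det\cG$. Let $Z_0\subset Z$ be the open set on which $\cU\subset\cG\subset TZ$ are subbundles. Its complement has codimension at least two.

\medskip\noindent\textbf{Step 1.} We construct almost seminegative metrics. The sections of Lemma \ref{lem:sections} define a singular metric on $\cO(1)$, over the bundle of lines in $\cG|_{Z_0}$, with curvature at least $-\eta\omega$. Vanishing to order $\mu\le j$ at a point of $\mathbb P^{r-1}$ imposes $\binom{\mu+r-2}{r-1}$ conditions on forms of degree $j$. So, for small $\eta$, the linear system on a general fiber has multiplicity less than $j/(r+1)$ at every point. By Skoda's lemma, the induced metric on $\cO(r+1)$ is integrable on that fiber.

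The direct image of $\cO(r+1)$ twisted by the relative canonical bundle is $\cG^\vee\otimes\det\cG^\vee$. We apply the positivity of the $L^2$ metric on such direct images \cite{BP08}, \cite[Theorem 21.1]{HPS18}, locally on $Z_0$. Dualizing and restricting to $\cL$, we obtain singular Hermitian metrics on $\cL$ whose log-norms $u_i$ are $\epsilon_i\omega$-psh on the total space, with $\epsilon_i\to0$.

\medskip\noindent\textbf{Step 2.} We pass to a limit. Let $v_1,\dots,v_k$ generate $\cL\otimes A^c$. The functions $\log\sum_j|v_j|_i^2$ extend to $C\omega$-psh functions on $Z$, with $C$ independent of $i$. Rescale the metrics so that these functions have supremum zero. Then the $u_i$ are locally uniformly bounded above and no subsequence tends to $-\infty$. So a subsequence converges in $L^1_{\rm loc}$ to a psh function $u$. The function $e^{2u}$ is a Hermitian form on almost every fiber. It is so on every fiber, since in a local frame it is the limit of its averages over small balls in the base. Thus we have a non-zero seminegative seminorm $h$ on $\cL|_{Z_0}$.

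\medskip\noindent\textbf{Step 3.} We show that $h$ is flat. Consider the multiplier ideal of $(\rk\cL)u$ on the bundle of lines in $\cL$. It is coherent. By Fubini's theorem and the Ohsawa--Takegoshi theorem, its zero set meets almost every fiber exactly in the projectivized kernel of $h$. So this kernel is given almost everywhere by a meromorphic section of a Grassmann bundle over $Z_0$. By Levi's extension theorem it is algebraic, of the form $\cU'\otimes\det\cG$ with $\cU'\subsetneq\cU$ saturated.

Now $h$ induces a seminegative metric on $(\cU/\cU')\otimes\det\cG$. By Lemma \ref{lem:flat}, this sheaf is null and tempered flat. Then $\cU'$ is null, so $\cU'=0$ by minimality. Since $K_\cG$ is pseudo-effective, Lemma \ref{lem:flat} also applies to $\det\cG$. Hence $\cU$ is tempered flat. Let $\bU$ be an irreducible summand of its local system.

\medskip\noindent\textbf{Step 4.} We construct $\fg$. Iterated brackets of flat sections define $\cO_W$-linear maps $\bigoplus_{1\le i\le k}\bU^{\otimes i}\otimes\cO_W\to\cG|_W$. They have polynomial growth by the Cauchy estimates, so they are algebraic. By Theorem \ref{thm:CP}(1), applied to the image, the kernel satisfies the hypotheses of Lemma \ref{lem:flat}(1). So the kernel is null and its induced metric is flat, which means that it is a flat subbundle. The image is therefore null and tempered flat. By Theorem \ref{thm:CP}(1) and Lemma \ref{lem:nu}, the image is saturated in codimension one on $W$. These images stabilize as $k$ grows, and give $\fg$ and $\cE$.
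\end{proof}

\section{Flows of flat vector fields}\label{sec:flows}

Let $\fg$ and $\cE\subset\cG$ be as in Proposition \ref{prop:lie}, or their pullbacks to a cover. Let $\mathbf E$ be the total space of $\fg\otimes\cO_W$. In a flat unitary frame we write its points as $(x,\xi)$, with $\xi\in\C^s$. Near the zero section, let $\phi(x,\xi)=\phi_\xi(x)$ be the time one flow of the vector field $\xi$ starting from $x$. Flat unit sections have polynomial growth as vector fields. So there is $c>0$ such that
\begin{equation}\label{eq:small}
\text{the flow stays within distance $\varrho/2$ of $x$ if }|\xi|\le\varrho^c/c,
\end{equation}
where $\varrho$ is the minimum of $\operatorname{dist}(x,Z\setminus W)$ and a small constant.

Call a meromorphic map from an open subset of $\mathbf E$ to $Z$ \emph{clean} if, outside an analytic set of codimension at least two, it is holomorphic with values in $W$ and has invertible derivative in $x$.

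\begin{lem}[Completeness]\label{lem:complete}
The map $\phi$ extends to a clean meromorphic map $\mathbf E\dashrightarrow Z$. For almost every $(x,\xi)$, the map $t\mapsto\phi(x,t\xi)$ is an entire curve in $W$.
\end{lem}
\begin{proof}
Let $R(x)$ be the supremum of the radii $R'$ such that $\phi$ extends cleanly to the product of a neighborhood of $x$ with $\{|\xi|<R'\}$. Then $-\log R$ is upper semicontinuous. We claim that it is psh or identically $-\infty$.

Over a ball in $W$, let $u$ be the largest psh minorant of $-\log R$, allowing $u\equiv-\infty$. Put $\Omega:=\{|\xi|<R(x)\}$ and $\Omega':=\{|\xi|<e^{-u(x)}\}$. Expansion in homogeneous polynomials of $\xi$ and Hartogs' lemma show that holomorphic functions on $\Omega$ extend to the pseudoconvex domain $\Omega'$. Meromorphic functions extend to the envelope of holomorphy \cite[\S3.6]{JP00}, so $\phi$ extends to $\Omega'$. Every hypersurface of $\Omega'$ meets $\Omega$: it has a global equation, whose inverse would otherwise extend holomorphically. Hence the extension is clean, and $-\log R=u$. This proves the claim.

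By \eqref{eq:small} and Lemma \ref{lem:concave}(3), $R$ is constant. Suppose that it is finite. Let $\mathbf E_R$ be the ball bundle of radius $R$, and let $\Sigma\subset\mathbf E_R$ be the exceptional set of codimension at least two. Since $\pi_1(\mathbf E_R\setminus\Sigma)=\pi_1(W)$, parallel transport along the flow extends from a neighborhood of the zero section to $\mathbf E_R\setminus\Sigma$. It lifts $\phi$ to a local biholomorphism $\Phi\colon\mathbf E_R\setminus\Sigma\to\mathbf E_R$, given in suitable flat frames by $(x,\xi)\mapsto(\phi(x,\xi),\xi)$. By Levi's theorem $\phi\circ\Phi$ extends meromorphically to $\mathbf E_R$, and it is clean. Near the zero section it equals $\phi(x,2\xi)$. So $R\ge2R$, a contradiction.

Finally, $\Sigma$ misses the zero section, and its image in the bundle of lines of $\mathbf E$ has measure zero. This gives the last assertion.
\end{proof}

\begin{lem}[Finite mass]\label{lem:mass}
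The current $\int_{|\xi|\le1}\phi_\xi^*\omega\,d\xi$ has finite mass on $W$.
\end{lem}
\begin{proof}
Over a ball in $W$, the closed positive current $\phi^*\omega$ has a psh potential $p(x,\xi)$. Let $\tau(x,y)$ be the mean of $p(x,\xi)-p(x,0)$ over the sphere $|\xi|=e^y$. This is independent of the potential and of the frame. The function $\tau(x,\operatorname{Re}\zeta)$ is $\omega$-psh on $W\times\C$, and $\tau$ is non-negative, convex and non-decreasing in $y$. By \eqref{eq:small}, $\tau$ is bounded on the set $e^y\le\varrho^c/c$.

For $\beta\ge0$ put $u_\beta(x):=\inf_y(\tau(x,y)-\beta y)$. By Kiselman's minimum principle \cite{Kis78}, $u_\beta$ is $\omega$-psh or identically $-\infty$. Taking $e^y=\varrho^c/c$ shows that it has logarithmic growth. Lemma \ref{lem:concave}(2) gives a bound independent of $\beta$:
\[
u_\beta+t_0\log|s_N|\le C+\sup_Ku_\beta\le C+\sup_K\tau(\cdot,0).
\]
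By Legendre duality $\tau(\cdot,0)=\sup_\beta u_\beta$, so $\tau(\cdot,0)$ has logarithmic growth. The mean $u$ of $p(x,\xi)-p(x,0)$ over the unit ball is $\omega$-psh and at most $\tau(\cdot,0)$. The current in question is a multiple of $\omega+dd^cu$, so Lemma \ref{lem:concave}(2) applies again.
\end{proof}

\begin{prop}\label{prop:group}
Let $g\colon Z\to S$ be a contraction, where $S$ may be a point. Assume that $\cE$ is tangent to the fibers and that $\fg$ has trivial monodromy on $F\cap W$ for a general fiber $F$. Then almost every fiber $F$ has a smooth projective model $F'$ on which $\fg$ consists of regular vector fields. The algebraic subgroup $G\subset\Aut^0(F')$ generated by their flows is commutative and not unipotent.
\end{prop}
\begin{proof}
After blowing up, we may assume that $\C(Z)$ is generated by finitely many morphisms $\psi_i\colon Z\to\mathbb P^1$. By Lemma \ref{lem:mass} and Fubini's theorem,
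\[
\int_{F\cap W}\phi_\xi^*\omega\wedge\omega^{\dim F-1}<\infty
\]
for almost every $F$ and almost every $\xi$ in the unit ball. The graph of $\psi_i\circ\phi_\xi$ over $F\cap W$ then has finite volume. By the theorems of Bishop and Chow, $\psi_i\circ\phi_\xi$ is a rational function on $F$.

Fix such an $F$, very general. By countability there is a finite-dimensional space $V\subset\C(F)$ with the following property for a set of small $\xi$ of positive measure: each $\psi_i\circ\phi_\xi$ is a quotient of two elements of $V$. This is a linear dependence among holomorphic functions on a small ball of $F$, hence an analytic condition on $\xi$. So it holds for all small $\xi$. These $\phi_\xi$ are birational, with inverse $\phi_{-\xi}$. The local action of the simply connected Lie group $\tilde G$ of $\fg$ therefore extends to an action by birational maps. The same condition is analytic near every point of $\tilde G$, so it holds on all of $\tilde G$. Thus the action has bounded degree.

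By Weil's regularization theorem \cite[Theorem 2.5]{Can14}, $\tilde G$ acts by automorphisms on a smooth projective model $F'$. Its image lies in $\Aut^0(F')$, because $\Aut(F')/\Aut^0(F')$ has no non-trivial divisible subgroup. Evaluation at finitely many general points embeds $\Aut^0(F')$ in a power of $F'$, and shows that $\tilde G\to\Aut^0(F')$ is holomorphic. So $\fg\subset\Lie G$.

The Zariski dense image of $\tilde G$ preserves $\fg$, hence so does $G$. Then $\tilde G$, and hence $G$, acts trivially on $\Lie G/\fg$. It follows that $\Lie[G,G]\subset\fg$. But $\fg$ contains the Lie algebra of no positive-dimensional algebraic subgroup, as its orbits would be tangent to $\cG$. So $G$ is commutative. It is not a vector group, for the same reason.
\end{proof}

\section{The purely transcendental case}\label{sec:trans}

\begin{prop}\label{prop:type}
Every null foliation $\cG\ne0$ has a cover of abelian or toric type.
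\end{prop}
\begin{proof}
We use induction on $\rk\cG$. Take $\bU$, $\fg$ and $\cE$ from Proposition \ref{prop:lie}.

\medskip\noindent\textbf{Case 1: $\bU$ has infinite monodromy.} By Selberg's lemma, there is a cover on which the monodromy group is torsion-free, with connected reductive Zariski closure $\mathsf M\ne1$. The $\mathsf M$-invariants form a proper subsystem of the irreducible system $\bU$, so they vanish. Let $F$ be a very general leaf closure of $\hat\cE$. We claim that the monodromy on $F\cap\hat W$ is trivial.

If the adjoint group $\mathsf M^{\rm ad}$ is non-trivial, apply Theorem \ref{thm:CDY} to it. Almost all the entire curves of Lemma \ref{lem:complete} are contracted in $Y$. So the map to $Y$ is given by first integrals of $\cE$, and $\pi_1(F\cap\hat W)$ has finite image in $\mathsf M^{\rm ad}$. Next, an algebraic $1$-form on $\hat W$ restricts to a flat section of $\hat\bU^\vee$ by Lemma \ref{lem:flat}(2), hence to zero. So the quasi-Albanese map of $\hat W$ is constant along $\hat\bU$, therefore along $\hat\fg$, and it contracts $F\cap\hat W$. Thus $\pi_1(F\cap\hat W)$ has finite image in $H_1(\hat W,\mathbb Z)$, and so in $\mathsf M^{\rm ab}$. As $\mathsf M\to\mathsf M^{\rm ad}\times\mathsf M^{\rm ab}$ has finite kernel, the claim follows.

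Let $G$ be the group of Proposition \ref{prop:group}. Suppose that $H^1(F,\C)=0$. Then $G$ is affine, so it is the product of a vector group and a non-trivial torus. The sections of a $G$-linearized very ample bundle have at least two weight spaces, and each contains a $G$-eigenvector. The ratio $\psi$ of two such eigenvectors is non-constant, and $\xi(\psi)/\psi$ is constant for $\xi\in\fg$. So the cover is of toric type for $\cE$. In Lemma \ref{lem:alb}, the map $\bU\otimes\cO_W\to\cE/\cK$ is non-zero, since $\bU$ generates $\fg$. It is flat by Lemma \ref{lem:flat}(2). Then $\bU$ has finite monodromy, a contradiction.

Hence the cover is of abelian type for $\cE$. Take $\cA'$ and $\alpha'$ from Lemma \ref{lem:alb}(3), and pass to a higher cover on which $\cA'$ acquires a level structure. The local monodromies on $\hat W$ are trivial, so the moduli map extends to $\hat W$. By Lemma \ref{lem:period} it is constant on a very general leaf closure $V$ of $\hat\cG$. So $\alpha'$ induces a non-constant rational map from $V$ to a fixed abelian variety, and $H^1(V,\C)\ne0$.

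\medskip\noindent\textbf{Case 2: $\bU$ has finite monodromy.} Take a cover that trivializes $\fg$. By Proposition \ref{prop:group}, with $S$ a point, $\fg$ generates a commutative algebraic group $G$ acting on a model of $\hat Z$. This group preserves $\hat\cG$, since the flows of $\fg$ do. So $\hat\cG$ and $\Lie G$ span a foliation. The general $G$-orbits are dense in the leaf closures of $\hat\cE$, so this foliation descends to a foliation $\cG^+$ on $Z$. Write $\cG^+=h^{-1}\cG_2$, where $h\colon Z\dashrightarrow Z_2$ and $\cG_2$ is the transcendental part. The map $\cG\to h^*\cG_2$ is generically surjective, and its kernel $\cG'$ contains $\cE$. In particular $\rk\cG_2<\rk\cG$.

Suppose that $\cG_2\ne0$. By flattening, choose $Z_2$ smooth and such that $h$ maps no divisor of $Z$ into codimension two. Outside codimension two we have $K_\cG\sim K_{\cG'}+h^*K_{\cG_2}+R$ with $R\ge0$. Apply Theorem \ref{thm:CP}(1) and Lemma \ref{lem:nu} on a resolution of $h$. They show that $\ks(K_{\cG_2})=0$ and that, outside codimension two, $h$ maps $W$ into the large set $W_2:=Z_2\setminus\Supp N_\sigma(K_{\cG_2})$. By induction $W_2$ has a cover of abelian or toric type for $\cG_2$. Its pullback is of the same type for $\cG$. Indeed, leaf closures dominate leaf closures, and regularity of $d\log\psi$ along the foliation is preserved by pullback.

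Suppose that $\cG_2=0$. First integrals of $\hat\cG$ are $G$-invariant, so a very general leaf closure $V$ of $\hat\cG$ is a leaf of $\hat\cG^+$. Choose $\xi_1,\dots,\xi_q\in\Lie G$ forming a basis of $TV/\hat\cG$ at the generic point. Here $q\ge1$, because $\cG$ is purely transcendental. Let $\theta$ be the rational $1$-form on $V$ that vanishes on $\hat\cG,\xi_2,\dots,\xi_q$ and satisfies $\theta(\xi_1)=1$. It is closed, since the $\xi_i$ commute and preserve $\hat\cG$. Local flows of $\hat\cG$ preserve $\theta$, so its polar divisor $D$ is invariant.

If $H^1(V\setminus D,\C)=0$, then $\theta$ has a rational primitive. This is a non-constant first integral on $V$, which is impossible. So $H^1(V\setminus D,\C)\ne0$. Then either $H^1(V,\C)\ne0$, or $D$ supports a non-zero principal divisor. The cover is of abelian or toric type accordingly.
\end{proof}

\begin{prop}\label{prop:index}
Let $\cG\ne0$ be a null foliation. There is $m\in\mathsf S_d$ such that, for $k\ge1$, $H^0(Z,kK_\cG)\ne0$ if and only if $m\mid k$.
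\end{prop}
\begin{proof}
\noindent\textbf{Step 1.} We define $m$ and show that $\lambda(m)\le d$. Repeated use of Proposition \ref{prop:type} and Lemma \ref{lem:alb} gives null foliations
\[
\cG=\cG_0\supsetneq\cG_1\supsetneq\dots\supsetneq\cG_e=0
\]
with tempered flat quotients, and local systems $\bW_i\subset(\bB_i)_\C$. Put $\bW:=\bigoplus\bW_i$ and $\bB:=\bigoplus\bB_i$, so that $\rk\bB\le2\delta(\cG)\le2d$. The line bundle $\det\cG$ is tempered flat with local system $\det\bW$, which has finite order $m$. By Lemma \ref{lem:flat}(2), $kK_\cG$ has a non-zero algebraic section on $W$ if and only if $m\mid k$. The divisor of such a section is supported on $N$, so it is effective by Lemma \ref{lem:nu}(3).

Let $\bV_1,\dots,\bV_l$ represent the $\Aut(\C)$-conjugacy classes of irreducible summands of $\bW$, and let $m_j$ be the order of $\det\bV_j$. Then $m\mid\lcm(m_1,\dots,m_l)$. Each $\bV_j$ has at least $\varphi(m_j)$ non-isomorphic conjugates, and all of them occur in $\bB_\C$. Assign each prime power $q>2$ exactly dividing $m$ to one index $j$ with $q\mid m_j$. A product of integers $\ge2$ is at least their sum, so
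\begin{equation}\label{eq:chain}
2\lambda(m)\le\sum_j\varphi(m_j)\le\sum_j\varphi(m_j)\rk\bV_j\le\rk\bB\le2\delta(\cG)\le2d.
\end{equation}

\medskip\noindent\textbf{Step 2.} It remains to exclude the case where $\lambda(m)=d$ and exactly one of $3$ and $4$ exactly divides $m$. In this case \eqref{eq:chain} consists of equalities, for every choice of filtration. So $\delta(\cG)=d$, every step is of abelian type, and every $\bV_j$ has rank one. In particular $\bW$ has finite monodromy.

Take a cover that trivializes $\bW$ and dominates all the covers used. The abelian schemes of Lemma \ref{lem:alb}(3) have trivial monodromy on it, so they are constant. We get maps from $\hat Z$ to abelian varieties, and the differential of the $i$-th map has kernel $\hat\cG_{i+1}$ on $\hat\cG_i$. Therefore the differential of the Albanese map $\alpha$ of $\hat Z$ is generically injective on $\hat\cG$.

Repeat Step 1 starting from this cover. The filtration now has one step, and $\bW\subset\Lie\operatorname{Alb}(\hat Z)$ is a representation of the Galois group of the cover. By \eqref{eq:P} and the equalities in \eqref{eq:chain}, $\alpha$ is generically finite and surjective, $\bB=H_1(\operatorname{Alb}(\hat Z),\Q)$, and $\bB_\C$ is a sum of distinct characters.

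Equality in the first inequality of \eqref{eq:chain} forces each $j$ to be assigned either a single $q$, with $\varphi(m_j)=\varphi(q)$, or the pair $\{3,4\}$. By our assumption, $\varphi(m_j)=2$ for some $j$. Then $\bV_j\oplus\overline{\bV}_j$ is a rational isotypic component of rank two. It is $H_1$ of an elliptic curve $E\subset\operatorname{Alb}(\hat Z)$ with $\Lie E=\bV_j\subset\bW$. The preimages of the general translates of $E$ are tangent to $\hat\cG$, contradicting pure transcendence.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
We may assume that $\cF\ne0$. Let $\pi\colon Z\to X$ be a resolution with reduced exceptional divisor $E$, and let $\cG:=\pi^{-1}\cF$. By Theorem \ref{thm:CP}(1) and Lemma \ref{lem:nu}, $\ks(K_\cG)=\ks(K_\cG+E)=0$. Hence $W:=Z\setminus\Supp(N_\sigma(K_\cG)+E)$ is large and $\cG$ is null. A section of $kK_\cF$ restricts to an algebraic section of $kK_\cG$ on $W$, and we saw in the proof of Proposition \ref{prop:index} that such sections extend to $Z$. So $H^0(X,kK_\cF)=H^0(Z,kK_\cG)$, and that proposition gives the first assertion.

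For the converse we first construct a block of index $q$ for every $q\ge1$. If $\varphi(q)\ge4$, a CM type of $\Q(\zeta_q)$ gives an abelian variety $A_q=\C^{\varphi(q)/2}/\mathbb Z[\zeta_q]$. The group $\mu_q$ acts faithfully on the first coordinate axis, and this line contains no non-zero lattice vector. If $\varphi(q)\le2$, let $A_q$ be the square of an elliptic curve on which $\mu_q$ acts by scalars, and choose any line containing no non-zero lattice vector. In both cases the line defines a purely transcendental foliation, and $\mu_q$ acts freely in codimension one. The induced foliation on $A_q/\mu_q$ has canonical class of order exactly $q$.

Let $m\in\mathsf S_d$. If $m\le2$, take the single block of index $m$. Otherwise take one block for each prime power $q>2$ exactly dividing $m$, with two changes: replace $3$ and $4$ by $12$ if both occur, and double one $q$ if $m\equiv2\pmod4$. The dimensions of these blocks add up to $w(m)$. Let $X$ be the product of the blocks and of a projective space, foliated by points, that brings the dimension to $d$. The product foliation $\cF$ is purely transcendental, and $K_\cF$ has order $m$. On any resolution the discrepancy divisor is exceptional and pseudo-effective, hence effective. So $\cF$ is canonical.
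\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:abundance}]
Combine Theorem \ref{thm:exact} and Proposition \ref{prop:reduction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
The list is $\mathsf S_3$. By Theorem \ref{thm:exact}, we need only show that the index $m$ lies in $\mathsf S_3$ when $\cF$ has rank two and algebraic rank one. After a crepant dlt modification \cite{CS21}, $X$ is $\Q$-factorial klt. By \cite[proof of Proposition 6.1]{LQ26}, there is a quasi-\'etale Galois cover $R\to X$, where $R$ is an equivariant compactification of a three-dimensional commutative group. Moreover, some deck transformation $\gamma$ acts affinely, and $m$ divides the order of its linear part on the period lattice of the maximal semi-abelian quotient. This lattice has rank at most six.

If $m\notin\mathsf S_3$, then $m\in\{15,20,24,30\}$. The lattice then has rank six, so $R$ is an abelian threefold. The characteristic polynomial of $\gamma$ is a product of cyclotomic polynomials $\Phi_u\Phi_v$ with $\varphi(u)=4$, $\varphi(v)=2$ and $v\nmid u$. Since $1$ is not an eigenvalue, $\gamma$ has a fixed point. So $\gamma^u\ne1$ fixes a surface pointwise, which is impossible for a quasi-\'etale cover.
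\end{proof}

\end{document}
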